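\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\N}{\mathbb N}
\newcommand{\U}{\mathcal U}
\newcommand{\A}{\mathcal A}
\newcommand{\co}{\operatorname{co}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lema}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ejem}[thm]{Example}
\newtheorem{rema}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Failure of normal structure in all renormings]{Failure of normal structure in all renormings of a reflexive Banach space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a reflexive Banach space $X$, with an unconditional basis of cardinality $\omega_1$, such that no equivalent norm on $X$ has normal structure and no equivalent norm on $X^*$ is $2$-rotund. Hence the renorming theorems of Zizler and Day--James--Swaminathan, and of Odell--Schlumprecht, do not extend from separable reflexive spaces to all reflexive spaces. More precisely, a quotient of $X$ can be renormed to have normal structure, or just asymptotic normal structure, only if it is separable, and a subspace of $X^*$ can be renormed to be $2$-rotund only if it is separable. The proof combines a compact family of finite sets, equipped with an ordinal rank, with a diagonal argument along a countably incomplete ultrafilter.
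\end{abstract}

\maketitle

\section{Introduction}

Normal structure was introduced by Brodskii and Milman \cite{BM}, and it has been a basic notion of metric fixed point theory since Kirk's theorem \cite{Kirk}. The property depends on the norm, so one asks which Banach spaces have it after an equivalent renorming. All superreflexive spaces do, by Enflo's theorem \cite{Enflo}. So do all separable spaces, because they can be renormed to be uniformly convex in every direction (Zizler \cite{Zizler}, Day, James and Swaminathan \cite{DJS}). On the other hand, $c_0(\Gamma)$ does not when $\Gamma$ is uncountable (see Landes \cite{Landes}).

This leaves the question of \textit{whether every reflexive Banach space has an equivalent norm with normal structure}. Kutzarova and Troyanski \cite{KT} found a reflexive space with no equivalent norm that is uniformly convex in every direction. That rules out the proof used in the separable case, but does not decide the question. Later, Dom\'inguez Benavides \cite{DB} renormed every reflexive space to have the fixed point property without going through normal structure, and the recent preprint \cite{OpenAI} obtains the fixed point property for the given norm. To the best of our knowledge, the question on normal structure has remained open.

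A second problem of the same kind concerns the $2$-rotund ($2R$) norms of Fan and Glicksberg \cite{FG}. A Banach space with such a norm is reflexive, and Milman \cite{Milman} asked \textit{whether every reflexive space has an equivalent $2R$ norm}. Odell and Schlumprecht \cite{OS} proved this for separable spaces. For arbitrary reflexive spaces, H\'ajek and Johanis \cite{HJ} obtained the weaker version in which norm convergence is replaced by weak convergence. Dilworth and Kutzarova \cite{DK}, who record the general problem as open, constructed $2R$ norms on the generalised Baernstein spaces of certain compact families, and on the duals of all generalised Baernstein spaces.

The purpose of this paper is to answer both questions in the negative. One generalised Baernstein space and its dual provide the two counterexamples. They have the least possible density, $\omega_1$, and no additional set-theoretic axiom is needed.

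Our argument has a parallel in the work of Garc\'ia-Lirola, Grelier and Rueda Zoca \cite{GGR} on extremal structure in ultrapowers. They prove that, if $\U$ is countably incomplete, every extreme point of the ultrapower of a bounded convex set is strongly extreme \cite[Theorem~3.8]{GGR}. Their method is to record a sequence of approximate configurations as sets of the product ultrafilter $\U\times\U$, and to splice them into one exact configuration. Failure of normal structure is also an exact condition, while the usual renorming arguments only give approximate ones. An ultrapower cannot be our example, since a reflexive ultrapower over a countably incomplete ultrafilter is superreflexive. Our diagonal argument takes place instead on the index set of a basis.

Three other ingredients are classical: James's non-distortion argument for $c_0$ \cite{James64}, Ulam's matrix \cite{Ulam}, and the use of compact families on uncountable sets as a source of examples \cite{BenSta,KT,LAT}. The new ingredient is an ordinal rank on such a family. Each union of two distant sets is paid for by a drop in rank. The drops force compactness, but they eventually have no effect on the norm, because a monotone real function on $\omega_1$ is eventually constant.

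The paper is organised as follows. Section~\ref{sec:notation} fixes the terminology and contains the diagonal argument (Proposition~\ref{prop:diagonal}), together with a proof of the known fact that generalised Baernstein spaces are reflexive.

In Section~\ref{sec:main} we construct the compact family and prove the main result, Theorem~\ref{thm:main}. It says that a Banach space contains a sequence with exact $c_0$-estimates on Schreier sets as soon as it contains uncountably many non-zero vectors whose signed sums over our family are bounded. This hypothesis is not affected by renorming.

In Section~\ref{sec:renormings} we show that such a sequence excludes normal structure, asymptotic normal structure and the Opial property in the space, and $2$-rotundity in its dual. The two counterexamples are given in Theorem~\ref{thm:example}. Finally, Theorem~\ref{thm:quotients} shows that, for the quotients of our space, the existence of any one of these renormings is equivalent to separability.

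\section{Notation and preliminary results}\label{sec:notation}

\subsection{Ultrafilters on $\omega_1$}

We write $\N=\{1,2,\ldots\}$ and identify $\omega_1$ with the set of countable ordinals. For non-empty finite sets $A,B\subset\omega_1$, the notation $A<B$ means $\max A<\min B$. We will use the following standard fact.

\begin{lema}\label{lem:constant}
Every non-increasing function $s\colon\omega_1\to[0,\infty)$ is eventually constant.
\end{lema}

\begin{proof}
Choose $\beta_n<\omega_1$ with $s(\beta_n)\to\inf s$. Then $\sup_n\beta_n<\omega_1$, and $s(\beta)=\inf s$ for all $\beta\geq\sup_n\beta_n$.
\end{proof}

For each $\gamma<\omega_1$ we fix an injective map
$$\rho(\cdot,\gamma)\colon\{\alpha:\alpha<\gamma\}\longrightarrow\N.$$
Thus, given $\gamma$ and $N\in\N$, there are at most $N$ ordinals $\alpha<\gamma$ with $\rho(\alpha,\gamma)\leq N$. For non-empty finite sets $A,B\subset\omega_1$ we put
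$$d(A,B)=\min\{\rho(\alpha,\gamma):\alpha\in A,\ \gamma\in B\}\quad\text{if }A<B,$$
and $d(A,B)=0$ otherwise.

We also fix an ultrafilter $\U$ on $\omega_1$ containing all sets with countable complement. A set $L\subset\omega_1\times\omega_1$ belongs to the \textit{product ultrafilter} $\U\times\U$ if
$$\{\eta:\{\xi:(\xi,\eta)\in L\}\in\U\}\in\U.$$
An ultrafilter is \textit{countably incomplete} if countably many of its members have empty intersection. Equivalently, some strictly positive function tends to $0$ along it \cite[Proposition~2.3]{GGR}. The next lemma, a form of Ulam's argument \cite{Ulam}, shows that $\U$ is countably incomplete and supplies many such functions, namely $\xi\mapsto(1+d(A,B_\xi))^{-1}$.

\begin{lema}\label{lem:ulam}
Let $k\in\N$ and let $(B_\xi)_{\xi<\omega_1}$ be pairwise disjoint subsets of $\omega_1$, each with $k$ elements. There is a countable set $E\subset\omega_1$ such that
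$$\lim_{\U,\xi}d(A,B_\xi)=\infty$$
for every non-empty finite set $A\subset\omega_1\setminus E$.
\end{lema}

\begin{proof}
For $N\in\N$ and $\xi<\omega_1$, the set
$$D_{N,\xi}=\{\alpha<\min B_\xi:\rho(\alpha,\gamma)\leq N\text{ for some }\gamma\in B_\xi\}$$
has at most $kN$ elements. Put
$$E_N=\{\alpha<\omega_1:\{\xi:\alpha\in D_{N,\xi}\}\in\U\}.$$
Since finitely many members of $\U$ have a common point, every finite subset of $E_N$ is contained in some $D_{N,\xi}$. Hence $|E_N|\leq kN$, and $E=\bigcup_NE_N$ is countable.

Let $A\subset\omega_1\setminus E$ be non-empty and finite, and let $N\in\N$. As $\U$ is an ultrafilter, $\{\xi:A\cap D_{N,\xi}=\emptyset\}\in\U$. As the sets $B_\xi$ are disjoint, $A<B_\xi$ for all but countably many $\xi$. Whenever both conditions hold we have $d(A,B_\xi)>N$.
\end{proof}

We can now give the diagonal argument, whose ultrafilter formulation follows the selection made in the proof of \cite[Theorem~3.8]{GGR}.

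\begin{prop}\label{prop:diagonal}
For each $m\in\N$, let $k_m,N_m\in\N$ and let $(B^m_\xi)_{\xi<\omega_1}$ be pairwise disjoint subsets of $\omega_1$, each with $k_m$ elements. Then there is a sequence $(\xi_m)_m$ in $\omega_1$ such that
$$d(B^n_{\xi_n},B^m_{\xi_m})\geq N_m\qquad\text{whenever }n<m.$$
In particular, $B^1_{\xi_1}<B^2_{\xi_2}<\cdots$.
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:ulam} to each of the families $(B^m_\xi)_\xi$, and let $E$ be the union of the resulting countable sets. For every $n$, the set $J_n=\{\eta:B^n_\eta\cap E=\emptyset\}$ has countable complement, so it belongs to $\U$. If $\eta\in J_n$ and $m>n$, then
$$I(n,m,\eta):=\{\xi:d(B^n_\eta,B^m_\xi)\geq N_m\}\in\U.$$
In other words, $\{(\xi,\eta):d(B^n_\eta,B^m_\xi)\geq N_m\}\in\U\times\U$, and the same set $J_n$ witnesses this for all $m>n$. Now choose recursively
$$\xi_m\in J_m\cap\bigcap_{n<m}I(n,m,\xi_n).$$
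This is possible because the right-hand side belongs to $\U$.
\end{proof}

\subsection{Normal structure and rotundity}

All Banach spaces are real, and subspaces are closed. Let $Z$ be a Banach space.

The space $Z$ has \textit{normal structure} if every bounded closed convex set $C\subset Z$ with more than one point contains a point $z$ such that
$$\sup_{w\in C}\|w-z\|<\diam C.$$
It has \textit{asymptotic normal structure} \cite{BaiSch} if, for every such $C$ and every sequence $(w_j)_j\subset C$ with $\|w_j-w_{j+1}\|\to0$, there is $z\in C$ with $\liminf_j\|w_j-z\|<\diam C$. Clearly, normal structure implies asymptotic normal structure. The space $Z$ has the \textit{Opial property} if $\liminf_n\|x_n\|<\liminf_n\|x_n-x\|$ whenever $(x_n)_n$ is weakly null and $x\neq0$.

Given $k\geq2$, the norm of $Z$ is $kR$ \cite{FG} if every sequence $(z_n)_n$ of unit vectors satisfying
$$\lim_{n_1,\ldots,n_k\to\infty}\|z_{n_1}+\cdots+z_{n_k}\|=k$$
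is norm convergent. A $2R$ norm is also called \textit{$2$-rotund}.

The following known results will only be needed for the converse implications in Theorem~\ref{thm:quotients}.

\begin{thm}\label{thm:separable}
Let $Z$ be a separable Banach space.
\begin{enumerate}
\item[(a)] $Z$ has an equivalent norm with normal structure \cite{DJS,Zizler}.
\item[(b)] $Z$ has an equivalent norm with the Opial property \cite{vD}.
\item[(c)] If $Z$ is reflexive, then it has an equivalent $2R$ norm \cite{OS}.
\end{enumerate}
\end{thm}

\subsection{Compact families and Baernstein spaces}

A family $\A$ of finite subsets of $\omega_1$ is \textit{hereditary} if it contains all subsets of its members. A hereditary family is \textit{compact} if every infinite subset of $\omega_1$ has a finite subset which is not in $\A$.

Let $\A$ be a compact hereditary family containing the singletons. The \textit{generalised Baernstein space} $Y_\A$ (see \cite{Baernstein,DK,KT}) is the completion of $c_{00}(\omega_1)$ under the norm
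$$\|y\|=\sup\Bigg(\sum_{i=1}^p\Big(\sum_{\gamma\in A_i}|y(\gamma)|\Big)^2\Bigg)^{1/2},$$
where the supremum runs over all $p\in\N$ and all pairwise disjoint sets $A_1,\ldots,A_p\in\A$. The unit vectors form a normalised $1$-unconditional basis of $Y_\A$. The next fact is known, and we prove it for the reader's convenience.

\begin{prop}\label{prop:reflexive}
The space $Y_\A$ is reflexive.
\end{prop}

\begin{proof}
Reflexivity is separably determined, and every separable subspace lies in the closed span of countably many unit vectors. By James's theorem that a space with a shrinking and boundedly complete basis is reflexive \cite{James50}, it suffices to check these two properties for every sequence of distinct unit vectors.

Since $\A$ is hereditary, disjointly supported vectors $y_1,\ldots,y_n\in c_{00}(\omega_1)$ satisfy
\begin{equation}\label{eq:lower}
\|y_1+\cdots+y_n\|^2\geq\|y_1\|^2+\cdots+\|y_n\|^2.
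\end{equation}
This gives bounded completeness. For the shrinking property, we show that every bounded disjointly supported sequence $(y_n)_n\subset c_{00}(\omega_1)$ is weakly null.

The set $K=\{u\in[-1,1]^{\omega_1}:\supp u\in\A\}$ is compact in the product topology. Indeed, if $\supp u\notin\A$, then some finite subset of $\supp u$ is not in $\A$, and this is an open condition on $u$. Hence the set $\Omega$ of all pairs $(\lambda,u)\in[0,1]^\N\times K^\N$ such that
$$\lambda_1\geq\lambda_2\geq\cdots,\qquad\sum_i\lambda_i^2\leq1,\qquad u_iu_j=0\ \text{ for }i\neq j,$$
is compact too. For $y\in c_{00}(\omega_1)$ define
$$\widehat y(\lambda,u)=\sum_{i=1}^\infty\lambda_i\langle u_i,y\rangle,\qquad(\lambda,u)\in\Omega.$$
The terms with $i>p$ contribute at most $p^{-1/2}\|y\|_1$, so the series converges uniformly and $\widehat y\in C(\Omega)$. By the Cauchy--Schwarz inequality and its equality case, $\|\widehat y\|_\infty=\|y\|$. Thus $Y_\A$ embeds isometrically into $C(\Omega)$.

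Fix $(\lambda,u)\in\Omega$ and $p\in\N$. For large $n$, the support of $y_n$ misses the finite supports of $u_1,\ldots,u_p$, and then
$$|\widehat{y_n}(\lambda,u)|\leq\Big(\sum_{i>p}\lambda_i^2\Big)^{1/2}\|y_n\|.$$
Therefore $(\widehat{y_n})_n$ is bounded and pointwise null. By dominated convergence, it is weakly null in $C(\Omega)$.
\end{proof}

We write $X_\A=Y_\A^*$. By reflexivity, the coordinate functionals $(e_\gamma)_{\gamma<\omega_1}$ form a normalised $1$-unconditional basis of $X_\A$. The definition of the norm of $Y_\A$ gives
\begin{equation}\label{eq:upper}
\Big\|\sum_{\gamma\in A}a_\gamma e_\gamma\Big\|\leq1\qquad\text{whenever }A\in\A\text{ and }|a_\gamma|\leq1\text{ for all }\gamma\in A.
\end{equation}

\section{Main results}\label{sec:main}

We first isolate the configuration that we want to find in every renorming. A non-empty finite set $F\subset\N$ is a \textit{Schreier set} if $|F|\leq\min F$.

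\begin{defi}
A sequence $(x_n)_n$ in a Banach space is \textit{cubical} if $\|x_n\|\to1$ and
$$\Big\|\sum_{n\in F}a_nx_n\Big\|\leq1$$
for every Schreier set $F$ and all scalars $a_n\in[-1,1]$.
\end{defi}

It is essential that the bound is $1$ and not $1+\varepsilon$. The following example, which is James's argument \cite{James64} on an uncountable set, shows where such exactness can come from.

\begin{ejem}
Let $\|\cdot\|$ be an equivalent norm on $c_0(\omega_1)$. Let $s(\beta)$ be the supremum of $\|x\|$ over the finitely supported vectors $x$ with $\|x\|_\infty\leq1$ and $\supp x\subset[\beta,\omega_1)$. By Lemma~\ref{lem:constant}, there are $\beta_0$ and $s_0>0$ such that $s(\beta)=s_0$ for all $\beta\geq\beta_0$. We can thus choose vectors $x_n$ of this kind, with disjoint supports in $[\beta_0,\omega_1)$, such that $\|x_n\|\to s_0$. The sequence $(x_n/s_0)_n$ is cubical.
\end{ejem}

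In this example every finite union of supports is again an allowed support, and for that reason the space contains $c_0$. To work in a reflexive space we have to restrict the supports to a compact family. Our main result says that this can be done without losing the conclusion.

\begin{thm}\label{thm:main}
There is a compact hereditary family $\A$ on $\omega_1$, containing the singletons, with the following property. Let $Z$ be a Banach space and let $(z_\gamma)_{\gamma<\omega_1}\subset Z$ satisfy
\begin{enumerate}
\item[(a)] $z_\gamma\neq0$ for uncountably many $\gamma$;
\item[(b)] $\sup\big\{\|\sum_{\gamma\in A}a_\gamma z_\gamma\|:A\in\A,\ |a_\gamma|\leq1\big\}<\infty$.
\end{enumerate}
Then $Z$ contains a cubical sequence.
\end{thm}

The proof occupies the next two subsections.

\subsection{A compact family with a rank}

By recursion on $|A|$, we assign to each non-empty finite set $A\subset\omega_1$ a \textit{rank} $r(A)\in\{-1\}\cup\omega_1$ such that
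\begin{equation}\label{eq:rankmin}
r(A)\leq\min A.
\end{equation}
Here $-1$ is smaller than every ordinal.

\begin{defi}\label{def:rank}
Put $r(\{\gamma\})=\gamma$. If $|A|\geq2$, an ordinal $\beta$ is \textit{admissible for $A$} if there is a splitting $A=A'\cup A''$ into non-empty sets $A'<A''$ such that
\begin{equation}\label{eq:adm1}
\beta<r(A'),\qquad\beta<r(A''),
\end{equation}
and
\begin{equation}\label{eq:adm2}
\rho(\alpha,\gamma)\geq\rho(\beta,\gamma)+|A|\qquad\text{for all }\alpha\in A',\ \gamma\in A''.
\end{equation}
We let $r(A)$ be the largest ordinal admissible for $A$, and put $r(A)=-1$ if there is none. Finally,
$$\A=\{\emptyset\}\cup\{A:r(A)\geq0\}.$$
\end{defi}

Let us check that the definition makes sense. By \eqref{eq:adm1} and the inductive hypothesis, $\beta<r(A')\leq\min A'=\min A$. So $\rho(\beta,\gamma)$ is defined in \eqref{eq:adm2}, and \eqref{eq:rankmin} holds for $A$. Moreover, every admissible $\beta$ satisfies
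$$\rho(\beta,\max A)\leq\rho(\min A,\max A).$$
As $\rho(\cdot,\max A)$ is injective, only finitely many ordinals are admissible for $A$. Hence there is a largest one if there is any.

\begin{lema}\label{lem:monotone}
If $A\subset\omega_1$ is finite and $\emptyset\neq B\subset A$, then $r(B)\geq r(A)$. In particular, $\A$ is hereditary.
\end{lema}

\begin{proof}
We use induction on $|A|$. There is nothing to prove if $|A|=1$ or $r(A)=-1$. Otherwise, let $A=A'\cup A''$ be a splitting which shows that $\beta=r(A)$ is admissible for $A$.

If $B\subset A'$, then $r(B)\geq r(A')>\beta$ by the inductive hypothesis. The case $B\subset A''$ is the same. In the remaining case, $B'=B\cap A'$ and $B''=B\cap A''$ are non-empty, and both have rank greater than $\beta$ by the inductive hypothesis. Condition \eqref{eq:adm2} passes to the splitting $B=B'\cup B''$ because $|B|\leq|A|$. So $\beta$ is admissible for $B$, and $r(B)\geq\beta$.
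\end{proof}

\begin{lema}\label{lem:compact}
The family $\A$ is compact.
\end{lema}

\begin{proof}
Suppose not. Then there are ordinals $\gamma_1<\gamma_2<\cdots$ such that $A_k=\{\gamma_1,\ldots,\gamma_k\}\in\A$ for every $k$. By Lemma~\ref{lem:monotone}, $(r(A_k))_k$ is a non-increasing sequence of ordinals. Hence there are $k_0\geq2$ and an ordinal $\beta$ such that $r(A_k)=\beta$ for all $k\geq k_0$.

Let $k\geq k_0$, and take a splitting which shows that $\beta$ is admissible for $A_k$. Its first part is $A_j$ for some $j<k$. By \eqref{eq:adm1} we have $r(A_j)>\beta$, and so $j<k_0$. Applying \eqref{eq:adm2} with $\alpha=\gamma_j$ and $\gamma=\gamma_{j+1}$, we get
$$k\leq\rho(\gamma_j,\gamma_{j+1})\leq\max_{1\leq i<k_0}\rho(\gamma_i,\gamma_{i+1}).$$
This is impossible for large $k$.
\end{proof}

\subsection{Cubical sequences}

We now combine the rank with the diagonal argument of Section~\ref{sec:notation}.

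\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\A$ be the family of Definition~\ref{def:rank}. It contains the singletons, and it is hereditary and compact by Lemmas~\ref{lem:monotone} and~\ref{lem:compact}. Let $(z_\gamma)_{\gamma<\omega_1}$ satisfy (a) and (b). For a non-empty finite set $A\subset\omega_1$ write
$$Q(A)=\Big\{\sum_{\gamma\in A}a_\gamma z_\gamma:|a_\gamma|\leq1\Big\}.$$

\smallskip
\textit{Step 1: stabilisation.} For $\beta<\omega_1$ put
$$s(\beta)=\sup\{\|x\|:x\in Q(A),\ r(A)\geq\beta\}.$$
The function $s$ is non-increasing, and it is finite by (b). It is strictly positive by (a), since $s(\beta)\geq\|z_\gamma\|$ for all $\gamma\geq\beta$. By Lemma~\ref{lem:constant} it is eventually constant. After multiplying all the $z_\gamma$ by one positive number, we may assume that there is $\beta_0<\omega_1$ with
\begin{equation}\label{eq:stable}
s(\beta)=1\qquad\text{for all }\beta_0\leq\beta<\omega_1.
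\end{equation}

\smallskip
\textit{Step 2: approximate maximisers.} Fix $m\in\N$. By recursion on $\xi<\omega_1$, we choose pairwise disjoint non-empty finite sets $B^m_\xi$ and vectors $v^m_\xi\in Q(B^m_\xi)$ such that
\begin{equation}\label{eq:maximisers}
r(B^m_\xi)\geq\beta_0+\omega\qquad\text{and}\qquad1-\frac1m<\|v^m_\xi\|\leq1.
\end{equation}
Indeed, at stage $\xi$ take a countable ordinal $\beta\geq\beta_0+\omega$ greater than all elements of the countably many sets already chosen. By \eqref{eq:stable}, there are a set $B$ with $r(B)\geq\beta$ and a vector in $Q(B)$ with norm in $(1-\frac1m,1]$. By \eqref{eq:rankmin}, $B$ is disjoint from the previous sets.

All elements of $B^m_\xi$ are at least $\beta_0+\omega$, so we can consider the two natural numbers
$$|B^m_\xi|\qquad\text{and}\qquad\max\{\rho(\beta_0+t,\gamma):\gamma\in B^m_\xi,\ t=0,1,\ldots,m\}.$$
Passing to an uncountable set of indices and relabelling, we may assume that they do not depend on $\xi$. Call them $k_m$ and $l_m$, respectively.

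\smallskip
\textit{Step 3: diagonalisation.} Apply Proposition~\ref{prop:diagonal} with
$$N_m=l_m+k_1+\cdots+k_m,$$
and put $A_m=B^m_{\xi_m}$ and $x_m=v^m_{\xi_m}$. Then $A_1<A_2<\cdots$, and $\|x_m\|\to1$ by \eqref{eq:maximisers}. Moreover,
\begin{equation}\label{eq:far}
\rho(\alpha,\gamma)\geq\rho(\beta_0+t,\gamma)+k_1+\cdots+k_m
\end{equation}
whenever $n<m$, $\alpha\in A_n$, $\gamma\in A_m$ and $0\leq t\leq m$.

\smallskip
\textit{Step 4: the exact estimate.} Let $F=\{n_1<\cdots<n_p\}$ be a Schreier set, so that $p\leq n_1$, and put $C_q=A_{n_1}\cup\cdots\cup A_{n_q}$. We claim that
\begin{equation}\label{eq:claim}
r(C_q)\geq\beta_0+(p-q)\qquad\text{for }q=1,\ldots,p.
\end{equation}
For $q=1$ this follows from \eqref{eq:maximisers}. Assume that it holds for some $q<p$. Put $m=n_{q+1}$ and $t=p-q-1$, and note that $0\leq t\leq m$. Consider the splitting $C_{q+1}=C_q\cup A_m$, in which $C_q<A_m$. Both parts have rank greater than $\beta_0+t$: the first by the inductive hypothesis, the second by \eqref{eq:maximisers}. Since $|C_{q+1}|\leq k_1+\cdots+k_m$, inequality \eqref{eq:far} gives \eqref{eq:adm2} for $\beta=\beta_0+t$. Thus $\beta_0+t$ is admissible for $C_{q+1}$, which proves \eqref{eq:claim}.

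In particular, $r(C_p)\geq\beta_0$. Let $a_n\in[-1,1]$ for $n\in F$. The sets $A_n$ are disjoint, so $\sum_{n\in F}a_nx_n\in Q(C_p)$. Consequently,
$$\Big\|\sum_{n\in F}a_nx_n\Big\|\leq s(\beta_0)=1,$$
and $(x_n)_n$ is cubical.
\end{proof}

\section{Renormings and reflexivity}\label{sec:renormings}

It remains to translate Theorem~\ref{thm:main} into statements about renormings. We start with the effect of a cubical sequence on the geometry of the space.

\begin{prop}\label{prop:diametral}
Let $(x_n)_n$ be a cubical sequence in a Banach space $Z$. Then $(x_n)_n$ is weakly null. Moreover, there are a weakly compact convex set $C\subset Z$ of diameter $1$ and a sequence $(w_j)_j\subset C$ such that $\|w_j-w_{j+1}\|\to0$ and
$$\lim_j\|w_j-z\|=1\qquad\text{for every }z\in C.$$
In particular, $Z$ fails normal structure, asymptotic normal structure and the Opial property.
\end{prop}

\begin{proof}
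Suppose that $f\in Z^*$ and that $|f(x_n)|\geq\delta>0$ for infinitely many $n$. These indices contain Schreier sets $F$ of arbitrarily large size. Choosing signs, we get $\delta|F|\leq\|f\|$ for all such $F$, a contradiction. So $(x_n)_n$ is weakly null. Take $k\geq2$ with $x_k\neq0$. Then $\|x_n-x_k\|\leq1=\lim_m\|x_m\|$ for all $n>k$, so the Opial property fails.

Now let
$$G=\{ax_n+bx_{n+1}:n\geq4,\ a,b\in[0,1]\}$$
and let $C$ be the closed convex hull of $G$. The set $G$ is relatively weakly compact, so $C$ is weakly compact by Krein's theorem. The difference of two elements of $G$ is a combination of at most four vectors $x_n$ with $n\geq4$, and its coefficients lie in $[-1,1]$. Hence $\diam C\leq1$. Equality holds because $0\in C$ and $\|x_n\|\to1$.

We define $(w_j)_j$ by listing, for $n=4,5,\ldots$ in turn, first the points
$$x_n+\frac tn\,x_{n+1}\qquad(t=0,\ldots,n-1)$$
and then the points
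$$\Big(1-\frac tn\Big)x_n+x_{n+1}\qquad(t=0,\ldots,n-1).$$
Then $\|w_j-w_{j+1}\|\to0$. Each $w_j$ has the form $x_p+cx_q$ with $|p-q|=1$ and $c\in[0,1]$, where $p,q\to\infty$ as $j\to\infty$.

Let $z$ be a convex combination of $g_1,\ldots,g_l\in G$. For large $j$, both $p$ and $q$ exceed all the indices that occur in $g_1,\ldots,g_l$. As the sequence is cubical, $\|x_p-cx_q+g_i\|\leq1$ for every $i$, and therefore $\|x_p-cx_q+z\|\leq1$. It follows that
$$1\geq\|w_j-z\|\geq2\|x_p\|-\|x_p-cx_q+z\|\geq2\|x_p\|-1.$$
So $\|w_j-z\|\to1$ for all $z\in\co(G)$, and by density for all $z\in C$.
\end{proof}

In the dual space, a cubical sequence produces almost isometric $\ell_1$-estimates.

\begin{prop}\label{prop:dual}
Let $(x_n)_n$ be a cubical sequence in a Banach space $Z$. Then there are unit vectors $f_n\in Z^*$ such that
\begin{equation}\label{eq:ell1}
\Big\|\sum_{n\in F}a_nf_n\Big\|\geq\sum_{n\in F}(2\|x_n\|-1)|a_n|
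\end{equation}
for every Schreier set $F$ and all scalars $a_n$. In particular, the norm of $Z^*$ is not $kR$ for any $k\geq2$.
\end{prop}

\begin{proof}
Choose unit vectors $f_n\in Z^*$ with $f_n(x_n)=\|x_n\|$. Let $F$ be a Schreier set and $n\in F$. Evaluating $f_n$ at $x_n+\sum_{m\in F\setminus\{n\}}\pm x_m$, with suitable signs, we obtain
$$\sum_{m\in F\setminus\{n\}}|f_n(x_m)|\leq1-\|x_n\|.$$
Given scalars $a_n$, choose $\sigma_n\in\{-1,1\}$ with $\sigma_na_n=|a_n|$, and put $x=\sum_{m\in F}\sigma_mx_m$. Then $\|x\|\leq1$ and $a_nf_n(x)\geq(2\|x_n\|-1)|a_n|$ for every $n\in F$. Summing over $n$ gives \eqref{eq:ell1}.

Fix $k\geq2$. If $n_1,\ldots,n_k\geq k$, then $\{n_1,\ldots,n_k\}$ is a Schreier set. Taking the multiplicities as coefficients in \eqref{eq:ell1}, we see that
$$\|f_{n_1}+\cdots+f_{n_k}\|\to k\qquad\text{as }n_1,\ldots,n_k\to\infty.$$
However, \eqref{eq:ell1} also gives $\|f_n-f_{n+1}\|\to2$, so $(f_n)_n$ does not converge.
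\end{proof}

From now on, $\A$ is the family of Definition~\ref{def:rank}, and we write $X=X_\A$. Thus $X^*=Y_\A$.

\begin{thm}\label{thm:example}
The space $X$ is reflexive and has a $1$-unconditional basis of cardinality $\omega_1$. Every Banach space $Z$ for which there is a bounded linear operator $T\colon X\to Z$ with nonseparable range contains a cubical sequence. In particular:
\begin{enumerate}
\item[(a)] no equivalent norm on $X$ has normal structure, asymptotic normal structure or the Opial property;
\item[(b)] no equivalent norm on $X^*$ is $2R$, or $kR$ for any $k\geq2$.
\end{enumerate}
\end{thm}

\begin{proof}
The first assertion follows from Lemmas~\ref{lem:monotone} and~\ref{lem:compact}, Proposition~\ref{prop:reflexive} and the comment after its proof.

Given $T$, put $z_\gamma=Te_\gamma$. The vectors $e_\gamma$ span a dense subspace of $X$ and the range of $T$ is nonseparable, so uncountably many $z_\gamma$ are non-zero. By \eqref{eq:upper}, the supremum in hypothesis (b) of Theorem~\ref{thm:main} is at most $\|T\|$. That theorem gives a cubical sequence in $Z$.

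In particular, we may take for $Z$ the space $X$ with any equivalent norm, and for $T$ the identity. Then Proposition~\ref{prop:diametral} gives (a). Since $X$ is reflexive, every equivalent norm on $X^*$ is the dual of an equivalent norm on $X$. Hence Proposition~\ref{prop:dual} gives (b).
\end{proof}

Normal structure and $2$-rotundity pass to subspaces, so one space answers both questions from the introduction.

\begin{coro}
The reflexive space $X\oplus_2X^*$ has density $\omega_1$. It has no equivalent norm with normal structure and no equivalent $2R$ norm.
\end{coro}

For the quotients of $X$, separability turns out to be the exact dividing line.

\begin{thm}\label{thm:quotients}
Let $Z$ be a quotient of $X$. The following assertions are equivalent:
\begin{enumerate}
\item[(i)] $Z$ is separable;
\item[(ii)] $Z$ has an equivalent norm with normal structure;
\item[(iii)] $Z$ has an equivalent norm with asymptotic normal structure;
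\item[(iv)] $Z$ has an equivalent norm with the Opial property;
\item[(v)] $Z^*$ has an equivalent $2R$ norm;
\item[(vi)] $Z^*$ has an equivalent $kR$ norm for some $k\geq2$.
\end{enumerate}
In particular, a subspace of $X^*$ has an equivalent $2R$ norm if and only if it is separable.
\end{thm}

\begin{proof}
The space $Z$ is reflexive, so it is separable if and only if $Z^*$ is. By Theorem~\ref{thm:separable}, (i) implies (ii), (iv) and (v). The implications (ii)$\Rightarrow$(iii) and (v)$\Rightarrow$(vi) are immediate.

Suppose that $Z$ is not separable. Applying Theorem~\ref{thm:example} to the quotient map, we find that $Z$ contains a cubical sequence for each of its equivalent norms. Then (iii) and (iv) fail by Proposition~\ref{prop:diametral}. Assertion (vi) fails by Proposition~\ref{prop:dual} and reflexivity.

For the last statement, note that every subspace $W$ of $X^*$ is weak$^*$ closed, so it is the dual of the quotient $X/W_\perp$.
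\end{proof}

\begin{rema}
Odell and Schlumprecht \cite{OS} also proved that every separable space has an equivalent norm for which a spreading model isometrically equivalent to the unit vector basis of $c_0$ (respectively $\ell_1$) can exist only if the space contains $c_0$ (respectively $\ell_1$). Both statements fail in density $\omega_1$. Indeed, if $(x_n)_n$ is cubical, $F$ is a Schreier set and $m\in F$, the triangle inequality gives
$$(2\|x_m\|-1)\max_{n\in F}|a_n|\leq\Big\|\sum_{n\in F}a_nx_n\Big\|\leq\max_{n\in F}|a_n|$$
whenever the maximum is attained at $m$. So every renorming of the reflexive space $X$ has an isometric $c_0$ spreading model. By \eqref{eq:ell1}, every renorming of $X^*$ has an isometric $\ell_1$ spreading model.
\end{rema}

\end{document}
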